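# The capacity region of interfering cells in the large-system limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to first order in the number N of base-station antennas, the Shannon capacity region of the two-cell Rayleigh-fading uplink, for all path losses, powers and loads. This includes the two-user fading MIMO interference channel in every interference regime. Han–Kobayashi rate splitting with white Gaussian codebooks comes within O(N^{17/18}) of every achievable rate vector, summed over all users. The result extends to any number of cells under a separation condition on the cross gains. The main tool is a replica formula that holds for arbitrary codebooks, uniformly in the blocklength.

## 1. Introduction

Huang, Tan and Rao [1] optimize powers and linear beamformers in cells that share no data. They describe the large-system limit through a dual uplink that depends only on channel statistics. Their receivers treat interference as noise. The question behind this line of work is how much such a network can carry when *every* code and decoder is allowed. With one user in each of two cells, this is the capacity problem for the Gaussian interference channel.

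### 1.1 Model

There are J ≥ 2 base stations. Station j has $N_j$ antennas, and $N=\max_j N_j$. User k has $M_k\ge1$ antennas and sends an independent message to station c(k). At time t, station j receives

$$Y_j(t)=\sum_k\sqrt{d_{jk}}\,H_{jk}(t)X_k(t)+Z_j(t).$$

The entries of $H_{jk}(t)$ are $\mathcal{CN}(0,1/N_j)$, those of $Z_j(t)$ are $\mathcal{CN}(0,1)$, and all are independent. The stations know the matrices. The users know only the gains $d_{jk}\ge 0$. A code of length n must satisfy $E\sum_t\|X_k(t)\|^2\le nM_kP_k$. For $M_k=1$, this is the dual network of [1] with fast fading.

Let $\mathcal C$ be the capacity region in nats, defined by letting n → ∞ with the network fixed. Let β bound the load and ρ the received signal-to-noise ratio (SNR):

$$\sum_{k:\,d_{jk}>0}M_k\le\beta N_j,\qquad \sum_k d_{jk}M_kP_k\le\rho N_j\qquad\text{for all }j.$$

Put α = max(1−β, 0).

For each user k, list the stations as j(k,1), …, j(k,J). The foreign stations come first, in increasing order of gain, and c(k) comes last. Let i(j,k) be the position of j in this list. Our hypothesis is

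$$d_{j(k,i),k}\le\alpha^2\,d_{j(k,i+1),k}\qquad\text{for all }k\text{ and }1\le i\le J-2.\tag{Sep}$$

It holds in each of these cases:

1. Every two-cell network, where it is vacuous.
2. Every network in which each user reaches at most one foreign station, such as cyclic, many-to-one and one-sided Wyner networks.
3. Fully connected networks with β < 1 in which each user's cross gains differ pairwise by a factor of at least $(1-\beta)^{-2}$. For β = 0.1, this is 0.92 dB.

### 1.2 Results

Let ψ(η) = η − 1 − log η. For a vector v of powers, define

$$L_j(v)=E\log\det\Big(I+\sum_k d_{jk}v_kH_{jk}H_{jk}^*\Big),$$

$$\Lambda_j(v,\eta)=\sum_kM_k\log(1+d_{jk}v_k\eta)+N_j\psi(\eta),\qquad \hat L_j(v)=\min_{\eta>0}\Lambda_j(v,\eta).$$

The minimizer solves the Tse–Hanly equation [13]

$$1-\eta=\frac1{N_j}\sum_kM_k\frac{d_{jk}v_k\eta}{1+d_{jk}v_k\eta},$$

so it lies in [α, 1].

A *power plan* consists of a finite-valued time-sharing variable τ and powers

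$$q_{k,0}(\tau)\ge q_{k,1}(\tau)\ge\dots\ge q_{k,J}(\tau)=0,\qquad Eq_{k,0}(\tau)\le P_k.$$

A *split* of a rate vector R is a choice of $0=r_{k,0}\le r_{k,1}\le\dots\le r_{k,J}=R_k$. For an integer vector ℓ, write $q_\ell=(q_{k,\ell_k})_k$.

Let $\mathcal R$ be the set of R for which some plan and split satisfy

$$\sum_k\big(r_{k,i(j,k)}-r_{k,\ell_k}\big)\le E\big[L_j(q_\ell)-L_j(q_{i(j,\cdot)})\big]\tag{1}$$

for every j and every ℓ with $0\le\ell_k\le i(j,k)$. Define $\hat{\mathcal R}$ in the same way with $\hat L_j$ in place of $L_j$. By Carathéodory's theorem the number of values of τ can be bounded, so both descriptions are finite-dimensional.

In the corresponding scheme, user k superposes J white Gaussian layers, and station j decodes the first i(j,k) of them. For J = 2, this is the Han–Kobayashi scheme [2].

**Theorem 1.** *Assume (Sep). Then $\mathcal R\subseteq\mathcal C$, and for every $R\in\mathcal C$ there is $R'\in\mathcal R$ with*

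$$\sum_k|R_k-R_k'|\le CN^{17/18}.$$

*The $\ell_1$ Hausdorff distance between $\mathcal C$ and $\hat{\mathcal R}$ is also at most $CN^{17/18}$. The constant C depends only on J, β and ρ.*

**Corollary 2 (exact limit).** *Fix a network satisfying (Sep), with region $\hat{\mathcal R}$, and multiply every $N_j$ by an integer λ → ∞.*

*(a) If every $M_k$ is also multiplied by λ, then $\mathcal C/\lambda$ converges to $\hat{\mathcal R}$ in Hausdorff distance.*

*(b) If instead every user is replaced by λ separate copies, then the set of R such that all copies of each user k can simultaneously achieve $R_k$ converges to $\hat{\mathcal R}$.*

Part (b) gives the limiting weighted max-min rate over all coding schemes.

### 1.3 Previous results

Exact results for Gaussian interference channels are known in special regimes, chiefly strong and noisy interference; see [3] for MIMO. For general parameters, the best results I know are approximations.

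- Etkin, Tse and Wang [4] obtained a one-bit gap for scalar channels.
- For fixed MIMO channels, Telatar and Tse [5] obtained a gap of at most $N_j$ bits for user j. Karmakar and Varanasi [6] gave explicit Gaussian schemes with gap O(N log N) when all antenna numbers are of order N.
- For fast fading, SNR-independent gaps appear in [7, 8], and the degrees of freedom in [9].
- Pang and Varanasi [10] obtained a constant gap for two scalar multiuser cells with one interfering user in each.

At fixed SNR the capacity itself is O(N), so these results do not determine the capacity per antenna. To my knowledge, Theorem 1 is the first to do so in all regimes, even for two users.

The Han–Kobayashi region is strictly suboptimal for some discrete channels [11]. A recent preprint [12] argues for Gaussian optimality in a model whose definition restricts the input ensembles. Here the codes are unrestricted.

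**Scope.** The constant C depends on the SNR, so Theorem 1 does not imply the constant-gap results. I do not treat instantaneous channel knowledge at the transmitters (the downlink setting of [1]), correlated fading, or networks that violate (Sep).

### 1.4 Method

The proof has two parts.

Section 2 replaces a random matrix by white Gaussian noise, for an *arbitrary* input. For i.i.d. inputs, this is the replica formula of Tanaka and Guo–Verdú [14], proved under further conditions in [15, 16]. I borrow the idea of adding one measurement at a time from Reeves and Pfister [15]. Arguing at a minimizer is inspired by Mourrat's Hamilton–Jacobi method [17]. The use of transport inequalities follows Polyanskiy and Wu [18].

Section 3 replaces all users' codes at once by layered Gaussian codes. It combines a minimax argument with a multi-parameter form of the single-crossing property of the minimum mean-square error (MMSE) [19].

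## 2. A replica formula for arbitrary inputs

In this section there is one receiver, with N antennas, and C denotes constants depending only on β. Let $X=(X_1,\dots,X_n)$ have any law, with $X_t\in\mathbb C^M$, M ≤ βN and $\bar\rho=E\|X\|^2/(nN)<\infty$.

A *row at time t* is a pair $(h,\,h^*X_t+z)$ with $h\sim\mathcal{CN}(0,I/N)$ and $z\sim\mathcal{CN}(0,1)$. Let $Y^i$ consist of i rows at every time. Thus $Y^N$ is the channel output together with the channel matrices. For $s\in[0,\infty)^n$, let

$$V_s=(\sqrt{s_t}\,X_t+Z_t')_{t\le n},\qquad Z_t'\sim\mathcal{CN}(0,I_M).$$

Unless stated otherwise, the Gaussian variables in an observation are independent of everything else.

**Theorem 3.** *(a) For every $\eta\in(0,1]^n$,*

$$I(X;Y^N)\le I(X;V_\eta)+N\sum_t\psi(\eta_t)+2\bar\rho\, n\sqrt N.$$

*(b) There are a random variable W, jointly distributed with X and taking at most $N^n$ values, and a vector $\xi=\xi(W)\in(0,1]^n$ with all $\xi_t\ge\alpha$, such that*

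$$I(X;Y^N)\ge I(X;V_\xi\mid W)+N\,E\sum_t\psi(\xi_t)-C(1+\bar\rho)\,nN^{17/18}.$$

We use three standard facts.

- **(F1)** If A and B are conditionally independent given (X, Ω), then I(X;A | B,Ω) ≤ I(X;A | Ω).
- **(F2)** Two independent observations $V_s$ and $V_{s'}$ are equivalent to one observation $V_{s+s'}$. For side information Ω, the I-MMSE identity [20] gives $\partial_{s_t}I(X;\Omega,V_s)=E\|X_t-E[X_t\mid\Omega,V_s]\|^2$.
- **(F3)** Talagrand's inequality [21]: any law μ can be coupled with the standard complex Gaussian law γ so that the mean squared distance is at most D(μ‖γ).

### 2.1 Proof of Theorem 3(a)

Let $F(i,l)=I(X;Y^i,V_{l\eta/N})$. Let $Nm_t(i,l)$ be the MMSE of $X_t$ from these observations, and put $D(i,l)=\sum_t\eta_tm_t(i,l)$. Then $0\le D\le n\bar\rho$, and D is nonincreasing in l.

By the maximum-entropy bound, a new row at time t adds information at most $\log(1+m_t)\le\psi(\eta_t)+\eta_tm_t$. Write $\Psi=\sum_t\psi(\eta_t)$. By (F1) and (F2),

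$$F(i+1,l-1)-F(i,l-1)\le\Psi+D(i,l-1),\qquad F(i,l)-F(i,l-1)\ge D(i,l).$$

Subtract, set l = N + a − i, and sum over 0 ≤ i < N:

$$F(N,a)-F(0,N+a)\le N\Psi+\sum_{i<N}\big[D(i,N+a-i-1)-D(i,N+a-i)\big].$$

Average over $a=0,\dots,\lceil\sqrt N\rceil-1$. For each i the bracket telescopes in a, so the average of the last sum is at most $\bar\rho n\sqrt N$. Finally, F(N,a) ≥ F(N,0) and $F(0,N+a)\le F(0,N)+an\bar\rho$. ∎

### 2.2 Two lemmas

**Lemma 4 (one row).** *Let $X\in\mathbb C^M$ be bounded and let Ω be any side information. Put*

$$\epsilon=\|X-E[X\mid\Omega]\|^2/N,\qquad \kappa=E\,\mathrm{tr}\big[\mathrm{Cov}(X\mid\Omega)^2\big]/N^2.$$

*Then a fresh row (h,y) satisfies $I(X;h,y\mid\Omega)\ge E\log(1+\epsilon)-14\sqrt\kappa$.*

*Proof.* Subtract E[X | Ω] from X. Let X′ be a conditionally independent copy of X given Ω, so that $E|X^*X'|^2=N^2\kappa$.

Given (Ω,h), the density of y is $p(y)=E_{X'}\,\pi^{-1}\exp(-|y-h^*X'|^2)$. Given (Ω,X), it is the $\mathcal{CN}(0,1+\epsilon)$ density φ. Hence

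$$I(X;h,y\mid\Omega)=E\log(1+\epsilon)-E\log\frac{p(y)}{\varphi(y)}.$$

Put $\omega=X^*X'/(N(1+\epsilon))$. Write $p/\varphi=T_1+T_2$, where $T_1$ collects the X′ with |ω| ≤ 1/2.

Let $y'=h^*X'+z'$ with fresh noise z′. Given (Ω,X,X′,y), the variable y′ is $\mathcal{CN}(\omega y,v)$ for some v ≥ 1 that does not depend on y. Its conditional density at the point y is the conditional mean of $\pi^{-1}\exp(-|y-h^*X'|^2)$. Therefore

$$E\Big[\frac{\exp(-|y-h^*X'|^2)}{\pi\varphi(y)}\,\Big|\,\Omega,X,X'\Big]=\int_{\mathbb C}\frac{\exp(-|1-\omega|^2|y|^2/v)}{\pi v}\,dy=\frac1{|1-\omega|^2}.$$

For |ω| ≤ 1/2, this is at most 1 + 6|ω|. So $ET_1\le1+6\sqrt\kappa$.

Let ν = P(|ω| > 1/2 | Ω,X). Then $T_2\le\nu(1+\epsilon)\exp(|y|^2/(1+\epsilon))$. Chebyshev's inequality gives E[ν(1+ε)] ≤ 4κ. Given (Ω,X), the variable $|y|^2/(1+\epsilon)$ is standard exponential, so $E\sqrt{T_2}\le4\sqrt\kappa$. By Jensen's inequality,

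$$E\log(T_1+T_2)\le2\log\big(\sqrt{ET_1}+E\sqrt{T_2}\big)\le14\sqrt\kappa.\qquad∎$$

The next lemma lets us make a low-entropy decision that depends on the noise, and then draw the noise afresh.

**Lemma 5 (resampling).** *Suppose $\|X_t\|^2\le NB$ for all t, where B ≥ 1. Let K be a random variable that determines $s\in[0,2]^n$, and let i ≤ N. Let g be the standard complex Gaussian vector that lists all vectors $\sqrt N h$ and all noises in $O=(Y^i,V_s)$. Allow g to depend on (X,K), with I(g;X,K) ≤ n.*

*Let $\tilde O$ be the same observation built from a copy $\tilde g$ independent of (X,K). Then*

$$I(X;\tilde O\mid K)\le I(X;O\mid K)+CBn\sqrt N.$$

*Proof.* Write $g=(\mathbf G_t,Z_t,Z_t')_t$, where $\mathbf G_t$ is an i × M matrix. Draw X′ from the law of X given K, and put $w_t=(X_t-X_t')/\sqrt N$. Define

$$\mathcal E=\sum_t\Big(\|\mathbf G_tw_t+Z_t\|^2-\|Z_t\|^2+\|\sqrt{Ns_t}\,w_t+Z_t'\|^2-\|Z_t'\|^2\Big),$$

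$$\iota(X,K,g)=-\log E_{X'}\exp(-\mathcal E).$$

This is the information density for independent noise, so $E\iota(X,K,\tilde g)=I(X;\tilde O\mid K)$.

For fixed K and a fixed observation, exp(ι) is a probability density in X with respect to the law of X given K. Thus $I(X;O\mid K)-E\iota(X,K,g)$ is the mean relative entropy of the true posterior with respect to this one. It is therefore nonnegative.

It remains to compare the two expectations of ι. The gradient of ι in g is an average of gradients of $\mathcal E$. Since $\|w_t\|\le2\sqrt B$,

$$\|\nabla_g\iota\|^2\le\Gamma(g):=CB^2\sum_t\big(\|\mathbf G_t\|_{\rm op}^2+\|Z_t\|^2+N\big).$$

The function Γ is convex. The standard bound $E\|\mathbf G_t\|_{\rm op}^2\le C(N+M)$ gives $E\Gamma\le CB^2nN$.

Apply (F3) conditionally on (X,K). This produces $\tilde g$ independent of (X,K) with $E\|g-\tilde g\|^2\le n$. On the segment from g to $\tilde g$, we have $\Gamma\le\Gamma(g)+\Gamma(\tilde g)$. Cauchy–Schwarz now gives $E|\iota(X,K,g)-\iota(X,K,\tilde g)|\le CBn\sqrt N$. ∎

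### 2.3 Proof of Theorem 3(b)

First assume $\|X_t\|^2\le NB$ for all t, with B ≥ 1. Put $\sigma=N^{-1/6}$ and $\theta=N^{-1/3}$. For 0 ≤ r ≤ N and s > 0, define

$$c_r(s)=\int_0^r\log^+\frac{x}{Ns}\,dx,\qquad \mu_r(s)=\Big(\frac r{Ns}-1\Big)_+.$$

Then $c_r'=-N\mu_r$. Also $c_r(s)=0$ for s ≥ 1, and $c_N(s)=N\psi(s)$ for s ≤ 1.

For a finite-valued random vector $S\in[\sigma,\infty)^n$ jointly distributed with X, put

$$\Phi_r(S)=I(X;S,Y^{N-r},V_S)+E\sum_tc_r(S_t),\qquad \Phi_r^*=\inf_S\Phi_r(S).$$

By data processing, replacing each $S_t$ by $\min(S_t,1)$ does not increase $\Phi_r$. Taking S ≡ σ gives

$$\Phi_0^*\le I(X;Y^N)+BnN^{5/6}.\tag{2}$$

We will show that, for 0 ≤ r < N,

$$\Phi_{r+1}^*\le\Phi_r^*+CBnN^{-1/6}.\tag{3}$$

Choose $S\in[\sigma,1]^n$ with $\Phi_r(S)\le\Phi_r^*+1/N$.

**Step 1: make the posterior covariance small.** For a scalar u ≥ 0, let $\Omega_u=(S,Y^{N-r},V_{S+u})$ and $\Sigma_t(u)=\mathrm{Cov}(X_t\mid\Omega_u)$. Note that $\|\Sigma_t(u)\|_{\rm op}\le NB$.

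Increase u by an amount ζ ≤ 1/(NB). Using the linear estimator conditionally on $\Omega_u$, we see that the total MMSE falls by at least

$$\sum_tE\,\mathrm{tr}\big[\zeta\Sigma_t^2(I+\zeta\Sigma_t)^{-1}\big]\ge\frac\zeta2\sum_tE\,\mathrm{tr}\,\Sigma_t^2.$$

The total MMSE is at most nNB. Dividing $[0,N^{-1/2}]$ into such steps, we find $u\le N^{-1/2}$ for which $\kappa_t=E\,\mathrm{tr}\,\Sigma_t(u)^2/N^2$ satisfies

$$\sum_t\kappa_t\le2BnN^{-1/2}.\tag{4}$$

Fix this u and write $\Omega=\Omega_u$. Put

$$\epsilon_t=\|X_t-E[X_t\mid\Omega]\|^2/N,\qquad a_t=\mu_r(S_t+2\theta).$$

**Step 2: near-minimality forces $\epsilon_t$ to be nearly at least $a_t$.** Let $A_t=\mathbf 1\{\epsilon_t<a_t\}$, and consider the competitor S′ = S + u + θA. Since u ≤ θ and $\mu_r$ is nonincreasing,

$$c_r(S_t')-c_r(S_t)\le-N\theta A_ta_t.\tag{5}$$

Let U be a fresh observation $V_{\theta A}$, and put K = (S,A,U). The Gaussian vector g behind $O=(Y^{N-r},V_{S+u})$ satisfies

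$$I(g;X,K)=I(g;A\mid X,S)\le H(A)\le n.$$

From $(K,\tilde O)$ one can compute S′ and observations $(Y^{N-r},V_{S'})$ whose Gaussian variables are independent of (X,S′). By Lemma 5, the information term in $\Phi_r(S')$ is therefore at most

$$I(X;\Omega)+I(X;A\mid\Omega)+I(X;U\mid\Omega,A)+CBn\sqrt N.$$

The first term is at most $I(X;S,Y^{N-r},V_S)+Bn\sqrt N$, by (F2). The second is at most n. The third is at most $N\theta\sum_tE[A_t\epsilon_t]$, because the information through a unit-noise Gaussian channel is at most the signal energy about any known center.

Combining these bounds with (5) gives

$$-\frac1N\le\Phi_r(S')-\Phi_r(S)\le-N\theta\sum_tE(a_t-\epsilon_t)_++CBn\sqrt N.$$

Hence

$$\sum_tE(a_t-\epsilon_t)_+\le CBnN^{-1/6}.\tag{6}$$

**Step 3: remove one row at every time.** Expand the lost information by the chain rule over the n removed rows. Each term is unchanged if its row is replaced by a fresh one. By (F1), it can then only decrease when the conditioning is enlarged to Ω. By Lemma 4, (4) and (6), the loss is at least

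$$\sum_t\big[E\log(1+\epsilon_t)-14\sqrt{\kappa_t}\big]\ge\sum_tE\log(1+a_t)-CBnN^{-1/6}.$$

The cost at time t increases by

$$c_{r+1}(S_t)-c_r(S_t)\le\log^+\frac{r+1}{NS_t}\le\log(1+a_t)+\frac1{N\sigma}+\frac{2\theta}\sigma.$$

So $\Phi_{r+1}(S)\le\Phi_r(S)+CBnN^{-1/6}$, which proves (3).

**Step 4: conclude for bounded X.** By (2) and (3), some $S\in[\sigma,1]^n$ satisfies

$$I(X;S,V_S)+NE\sum_t\psi(S_t)\le I(X;Y^N)+CBnN^{5/6}.$$

Let $\xi_t=\lfloor NS_t\rfloor/N$ and W = ξ. Data processing gives $I(X;V_\xi\mid W)\le I(X;S,V_S)$. Also $\psi(\xi_t)-\psi(S_t)\le1/\lfloor N\sigma\rfloor$. This proves the inequality in (b) with error $CBnN^{5/6}$.

**Step 5: remove the bound.** For general X, take $B=N^{1/9}$ and $T=\{t:\|X_t\|^2>NB\}$. Let $\bar X$ be X with the blocks in T set to zero. Apply Step 4 to $\bar X$, generating W from $\bar X$.

The output for $\bar X$ can be simulated from $(Y^N,T)$, so $I(\bar X;\bar Y^N)\le I(X;Y^N)+n$. In the other direction, condition on T and use (F1), the maximum-entropy bound and $\log(1+x)\le\sqrt x$:

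$$I(X;V_\xi\mid W)\le n+I(\bar X;\bar V_\xi\mid W)+E\sum_{t\in T}\sqrt{M\,E[\|X_t\|^2\mid W,T]}.$$

Since $E|T|\le n\bar\rho/B$, Cauchy–Schwarz bounds the last term by $nN\bar\rho\sqrt{\beta/B}$. The total error is at most $C(1+\bar\rho)nN^{17/18}$.

Finally, suppose α > 0. For each value w, the derivative of $I(X;V_\xi\mid W=w)+N\sum_t\psi(\xi_t)$ in $\xi_t$ is at most $M/\xi_t+N-N/\xi_t$. This is nonpositive for $\xi_t\le\alpha$. We may therefore replace $\xi_t$ by $\max(\xi_t,\alpha)$, keeping W unchanged. ∎

### 2.4 Gaussian inputs

We need the classical log-determinant formula with an error linear in the power.

**Lemma 6.** $|L_j(v)-\hat L_j(v)|\le C\big(1+\sum_kd_{jk}M_kv_k/N_j\big)N_j^{17/18}$.

*Proof.* Apply Theorem 3 with N = N_j, n = 1 and independent Gaussian coordinates $x_i$. Their variances $a_i$ are the nonzero numbers $d_{jk}v_k$, each repeated $M_k$ times. Part (a) gives the upper bound on $L_j$.

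For the lower bound, let $\gamma_w$ be the $\mathcal{CN}(0,\mathrm{diag}(1+\xi(w)a_i))$ law. Put $E_i=|x_i|^2/a_i$ and $b_i=\xi a_i/(1+\xi a_i)$. Then

$$I(X;V_\xi\mid W)=E\sum_i\log(1+\xi a_i)-E\sum_ib_i(1-E_i)-E\,D(P_{V_\xi|W}\|\gamma_W).$$

By data processing, the last term is at most I(X;W) ≤ log N. For fixed $b\in[0,1]^M$ and z > 0, we have $\log E\exp(z\sum_ib_i(1-E_i))\le Mz^2/2$. Since W takes at most N values, $E\sum_ib_i(1-E_i)\le\sqrt{2M\log N}$. Now apply part (b). ∎

## 3. Replacing arbitrary codes by Gaussian layers

From now on, C depends only on J, β and ρ. Fix a code of length n with rate vector R. Assume that at each station the conditional entropy of its own messages, given its output, is at most n. By Fano's inequality, every point of $\mathcal C$ is a limit of rate vectors of such codes.

### 3.1 Decoupling the users

Let $\mathcal U_j$ be the set of users served by station j, and $\mathcal O_j$ the set of all other users. When stacking inputs at station j, we omit users with $d_{jk}=0$.

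Apply Theorem 3(b) at station j to the stacked input $(\sqrt{d_{jk}}X_k)_{k\in\mathcal O_j}$. This gives $W_j$ and $\xi^j$. Draw the $W_j$ independently given the codewords, and put $W=(W_1,\dots,W_J)$. Then H(W) ≤ Jn log N.

Our time-sharing variable is τ = (t,W), where t is uniform on {1,…,n} and independent of W. A *profile* is a nonnegative function of τ, and profiles are ordered pointwise. For a profile s, define

$$f_k(s)=\tfrac1n I\big(X_k;V_{s(\cdot,W)}\mid W\big),$$

where V observes $X_k$ alone. Then $0=f_k(0)\le f_k(s)\le R_k$.

**Lemma 7.** *There is $\delta=CN^{17/18}$ such that, for every j, every $A\subseteq\mathcal U_j$ and every profile 0 < η ≤ 1,*

$$\sum_{k\in A}\big[f_k(d_{jk}\eta)-R_k\big]+\sum_{k\in\mathcal O_j}\big[f_k(d_{jk}\eta)-f_k(d_{jk}\xi^j)\big]+N_jE\big[\psi(\eta)-\psi(\xi^j)\big]\ge-\delta.$$

*Proof.* For a set B of users, let F(B) be the information that station j obtains about their codewords when all other signals are removed. Reveal the messages of $\mathcal U_j\setminus A$. The entropy assumption and the chain rule give

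$$n\sum_{k\in A}R_k\le F(A\cup\mathcal O_j)-F(\mathcal O_j)+n.$$

For the first term, condition on W at a cost of at most H(W). Apply Theorem 3(a) for each value of W, and then (F1) across users:

$$\tfrac1nF(A\cup\mathcal O_j)\le\sum_{k\in A\cup\mathcal O_j}f_k(d_{jk}\eta)+N_jE\psi(\eta)+C\sqrt N.$$

For the second term, use Theorem 3(b). By (F1), its bound remains valid when we condition on W instead of $W_j$.

Given W, the sum of the users' individual informations exceeds their joint information by the total correlation of their observations. By data processing and the independence of the codewords, this is at most

$$\sum_{k\in\mathcal O_j}H(X_k\mid W)-H(X_{\mathcal O_j}\mid W)\le H(W).$$

Thus

$$\tfrac1nF(\mathcal O_j)\ge\sum_{k\in\mathcal O_j}f_k(d_{jk}\xi^j)+N_jE\psi(\xi^j)-CN^{17/18}.$$

Combining the bounds proves the lemma. ∎

### 3.2 One user

Drop the index k. For τ = (t,w), let $p(\tau)=E[\|X(t)\|^2\mid W=w]/M$, so that Ep ≤ P. Let $Mm_\tau(s)$ be the MMSE of X(t) from $V_{s(\cdot,w)}$, given W = w.

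For s′ ≥ s, a scalar linear correction based on the additional observation at time t gives

$$m_\tau(s')\le\frac{m_\tau(s)}{1+(s'(\tau)-s(\tau))\,m_\tau(s)}.$$

We can therefore define a profile Q(s) by

$$m_\tau(s)=\frac{Q_\tau(s)}{1+s(\tau)Q_\tau(s)}.$$

The preceding inequality says that Q is nonincreasing in s. In particular, 0 ≤ Q(s) ≤ p.

For a profile q, put $G(s,q)=M\,E\log(1+sq)$. By (F2),

$$\frac{\partial}{\partial s(\tau)}\big[f(s)-G(s,q)\big]\quad\text{has the sign of}\quad Q_\tau(s)-q(\tau).\tag{7}$$

**Lemma 8.** *Fix a profile b, and write $\phi_q(s)=f(b)+G(s,q)-G(b,q)$.*

*(i) f(s) ≤ G(s,p) for all s.*

*(ii) If q ≤ Q(b), then $f(s)\le\phi_q(s)$ for all s ≤ b.*

*(iii) Let $s^1\le\dots\le s^h$ be a chain of profiles, possibly empty. Let u be the pointwise maximum of b and the chain. Then there is q with Q(u) ≤ q ≤ Q(b) such that $f\le\phi_q$ at every $s^l$ and at every s ≥ u.*

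*Proof.* Parts (i) and (ii) follow by integrating (7) along the segments from 0 to s and from s to b, respectively.

For (iii), put $u^0=b$ and $u^l=\max(b,s^l)$, so that $u^h=u$. Let l(τ) be the largest l with $u^l(\tau)=b(\tau)$, and set

$$q(\tau)=Q_\tau(u^{l(\tau)}).$$

Then Q(u) ≤ q ≤ Q(b). Write D = f − G(·,q). We must show that D ≤ D(b) at the stated profiles.

On the segment from $u^{l-1}$ to $u^l$, only coordinates with l(τ) ≤ l−1 move. For those, $Q_\tau\le q(\tau)$ along the segment. By (7), $D(u^l)\le D(u^{l-1})$, and so $D(u^l)\le D(b)$.

On the segment from $s^l$ to $u^l$, only coordinates with $s^l(\tau)<b(\tau)$ move. These have l(τ) ≥ l, so $Q_\tau\ge Q_\tau(u^l)\ge q(\tau)$ along the segment. Hence $D(s^l)\le D(u^l)\le D(b)$.

Above u we have Q ≤ q, so D(s) ≤ D(u) ≤ D(b) for s ≥ u. ∎

### 3.3 All users at once

For 1 ≤ i < J, put $b_{k,i}=d_{jk}\xi^j$, where j = j(k,i). Since $\alpha\le\xi^j\le1$, (Sep) gives $b_{k,1}\le\dots\le b_{k,J-1}$.

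Call q *admissible* if $q_{k,0}=p_k$, $q_{k,J}=0$ and

$$Q_k(b_{k,i+1})\le q_{k,i}\le Q_k(b_{k,i})\qquad(1\le i<J),$$

where the lower bound is read as 0 for i = J−1. Every admissible q is a power plan. Given such a q, set $r_{k,0}=0$, $r_{k,J}=R_k$ and

$$r_{k,i}=f_k(b_{k,i})-G_k(b_{k,i},q_{k,i})\qquad(1\le i<J).$$

For 0 ≤ i ≤ J, put $\phi_{k,i}(s)=r_{k,i}+G_k(s,q_{k,i})$.

These rates form a split of R. Indeed, Lemma 8(ii) gives $r_{k,1}=\phi_{k,1}(0)\ge0$. For 1 ≤ i < J, we also have

$$\phi_{k,i+1}(b_{k,i})\ge f_k(b_{k,i})=\phi_{k,i}(b_{k,i}).$$

This follows from Lemma 8(ii), or from $f_k\le R_k$ when i+1 = J. Since $q_{k,i+1}\le q_{k,i}$, it forces $r_{k,i+1}\ge r_{k,i}$.

A *test* for station j is a pair (ℓ,η), where $0\le\ell_k\le i(j,k)$ and η is a positive profile with $\alpha\le\eta\le\xi^j$. Its *slack* is

$$\Theta=\sum_k\big[\phi_{k,\ell_k}(d_{jk}\eta)-\phi_{k,i(j,k)}(d_{jk}\xi^j)\big]+N_jE\big[\psi(\eta)-\psi(\xi^j)\big].$$

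The subtracted term equals $R_k$ for $k\in\mathcal U_j$ and $f_k(d_{jk}\xi^j)$ for $k\in\mathcal O_j$. In particular, it does not depend on q.

**Proposition 9.** *Some admissible q gives every test, at every station, slack at least −δ.*

*Proof.* **Concavity.** For 1 ≤ i < J, use the coordinates $x_{k,i}=q_{k,i}/(1+b_{k,i}q_{k,i})$. In these coordinates the admissible set is a compact box, and

$$\phi_{k,i}(s)=f_k(b_{k,i})+M_kE\log\big(1+(s-b_{k,i})x_{k,i}\big).$$

So every slack is continuous and concave in x.

By compactness, it suffices to treat finitely many tests. By the minimax theorem for concave–linear functions, it then suffices to find, for each convex combination of their slacks, an admissible q that makes the combination at least −δ. By continuity, rational weights suffice. So fix a finite list of tests, with repetitions allowed. We must make its average slack at least −δ.

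**Sorting.** Consider the tests in the list that belong to one station. For each τ separately, sort the values η(τ) in increasing order. For each k separately, sort the labels $\ell_k$ in increasing order. The result is again a list of tests.

For every admissible q, sorting does not increase the total slack. To see this, note that the only terms involving both a label and a value of η are positive multiples of

$$\log\big(1+d_{jk}\,q_{k,\ell_k}(\tau)\,\eta(\tau)\big).$$

The function log(1+vη) has a positive mixed derivative in v and η. By the rearrangement inequality, its sum is smallest when v and η are oppositely ordered. After sorting they are, because $q_{k,\ell}$ is nonincreasing in ℓ.

We may therefore assume that the profiles η at each station form a chain.

**Choice of q.** We choose q so that, in every listed test,

$$\phi_{k,\ell_k}(d_{jk}\eta)\ge f_k(d_{jk}\eta)\qquad\text{whenever }\ell_k<J.\tag{8}$$

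Label 0 is covered by Lemma 8(i).

Fix k and a label 1 ≤ i < J. Write $d_a=d_{j(k,a),k}$, so that $d_J$ is the user's own gain. Only stations in positions a ≥ i can use label i. A profile $d_a\eta$ from position a takes values in $[\alpha d_a,d_a]$. Profiles from position i are at most $b_{k,i}$, so Lemma 8(ii) covers them for any admissible choice.

For the positions a > i, apply Lemma 8(iii) with $b=b_{k,i}$, as follows.

- *Case i = J−1.* Use the chain of profiles $d_J\eta$ from the user's own station. No other position remains.
- *Case i < J−1 and $d_J\le\alpha d_{i+1}$.* Use the same chain. By (Sep), $u\le\alpha d_{i+1}$. Hence $b_{k,i+1}$ and all profiles from positions i < a < J are at least u.
- *Case i < J−1 and $d_J>\alpha d_{i+1}$.* Use the empty chain, so that $u=b_{k,i}\le d_i$. By (Sep), $\alpha d_a\ge d_i$ for all a > i, including a = J. Hence $b_{k,i+1}$ and all profiles from those positions are at least u.

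In each case, the resulting $q_{k,i}$ lies in its admissible interval and satisfies (8).

Finally, apply Lemma 7 with $A=\{k\in\mathcal U_j:\ell_k<J\}$. Together with (8), it shows that every test in the sorted list has slack at least −δ. ∎

## 4. Proofs of the main results

### 4.1 Achievability

This is standard superposition coding with coded time sharing [2, 22]. Split message k into parts of rates $r_{k,i}-r_{k,i-1}$. For each value of the first i parts, draw an independent layer-i codeword with entries $\mathcal{CN}(0,q_{k,i-1}(\tau)-q_{k,i}(\tau))$. Each user transmits the sum of its layers.

Station j jointly decodes the first i(j,k) layers of each user k. Averaged over the codebooks, the remaining layers act as Gaussian noise.

Classify each wrong candidate by the number $\ell_k$ of initial parts of user k that are correct. The number of candidates of type ℓ has exponent at most the left side of (1). The conditional mutual information in the corresponding packing bound is the right side of (1). Reduce the positive layer rates and the powers slightly, and take limits. This gives $\mathcal R\subseteq\mathcal C$.

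### 4.2 Removing an additive error

**Lemma 10.** *If a plan and a split of R satisfy every inequality (1) up to an additive error ε, then R is within $\ell_1$ distance Jε of $\mathcal R$. The same holds with $\hat L_j$ and $\hat{\mathcal R}$.*

*Proof.* Both $L_j$ and $\hat L_j$ are nondecreasing and submodular in v. For $L_j$, submodularity holds because the mixed second derivatives of the log-determinant are nonpositive. For $\hat L_j$, it follows by minimizing over η and η′ in

$$\Lambda_j(v\vee v',\eta\wedge\eta')+\Lambda_j(v\wedge v',\eta\vee\eta')\le\Lambda_j(v,\eta)+\Lambda_j(v',\eta').$$

Let $y_{k,i}=r_{k,i}-r_{k,i-1}$. For fixed j, the inequalities (1) have the form $y(T)\le\varrho(T)$, where T ranges over the sets $\{(k,i):\ell_k<i\le i(j,k)\}$. These sets are closed under union and intersection, and $\varrho$ is nonnegative and submodular on them.

Choose a maximal vector $y^j$ with $0\le y^j\le y$ that satisfies these inequalities without error. Every coordinate with $y^j<y$ lies in a set whose inequality is tight. By submodularity, the union T of all tight sets is tight. Hence

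$$\|y-y^j\|_1=y(T)-\varrho(T)\le\varepsilon.$$

The coordinatewise minimum of the $y^j$ satisfies the constraints of all stations, and it is within Jε of y. ∎

### 4.3 Proof of Theorem 1

Take a code as in Section 3, with the plan and split given by Proposition 9. Fix j and ℓ, and put $v=q_\ell$ and $v'=q_{i(j,\cdot)}$. Then v ≥ v′.

For each τ, let $\eta^*$ minimize $\Lambda_j(v,\cdot)$, and put $\eta=\min(\eta^*,\xi^j)$. Since $\eta^*\ge\alpha$, the pair (ℓ,η) is a test. We claim that, for each τ,

$$\hat L_j(v)-\hat L_j(v')\ge\Lambda_j(v,\eta)-\Lambda_j(v',\xi^j).\tag{9}$$

If $\eta^*\le\xi^j$, this follows from $\hat L_j(v')\le\Lambda_j(v',\xi^j)$. Otherwise, the left side is at least $\Lambda_j(v,\eta^*)-\Lambda_j(v',\eta^*)$. This difference is nondecreasing in its common second argument, because v ≥ v′. Lowering that argument to $\xi^j$ gives (9).

The slack of the test (ℓ,η) equals

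$$E\big[\Lambda_j(v,\eta)-\Lambda_j(v',\xi^j)\big]-\sum_k\big(r_{k,i(j,k)}-r_{k,\ell_k}\big),$$

and it is at least −δ. By (9), all inequalities (1) hold for $\hat L_j$ up to the error δ. By Lemma 6 and the average power constraints, they hold for $L_j$ up to $CN^{17/18}$. Lemma 10 now places R within $CN^{17/18}$ of both $\hat{\mathcal R}$ and $\mathcal R$. Taking limits of code rates extends this to every point of $\mathcal C$.

Lemmas 6 and 10 also place every point of $\hat{\mathcal R}$ within $CN^{17/18}$ of $\mathcal R$, which lies in $\mathcal C$ by Section 4.1. ∎

### 4.4 Proof of Corollary 2

Both scalings preserve J, β, ρ and (Sep).

In (a), each $\hat L_j$ is multiplied by λ, and hence so is $\hat{\mathcal R}$. The claim follows from Theorem 1.

In (b), letting the copies of each user cooperate gives the network in (a). This yields the outer bound.

For the inner bound, take $R\in\hat{\mathcal R}$ and give all copies of user k that user's plan and split. In the $\hat L_j$ version of (1), the right side minus the left side is concave in the fractions of copies that carry each label, since $\hat L_j$ is a minimum of affine functions of those fractions. It is therefore smallest when all copies of each user carry the same label. There it is nonnegative, because it is λ times its value in the original network.

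Theorem 1 now gives an achievable vector within $\ell_1$ distance $O(\lambda^{17/18})$ of the repeated vector R. Time sharing over permutations of the copies equalizes their rates. The error per user is then $O(\lambda^{-1/18})$. ∎
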